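\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\indiq}{{\bf 1}}
\newcommand{\tf}{{\tilde f}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Landau equation with Dirac masses]
{Uniqueness for the homogeneous Landau equation with a Coulomb potential
and Dirac masses in the initial condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially homogeneous Landau equation with a Coulomb potential
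when the initial condition is a finite sum of Dirac masses plus a bounded,
decaying density. No smallness or symmetry is assumed. We show that there is
exactly one solution which is dominated, near each Dirac mass, by an integrable
power of the self-similar variable. This solution is global, and each Dirac mass
opens into an isotropic Maxwellian with an explicit temperature. Its supremum is
of order $t^{-3/2}$, far beyond the critical rate $t^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

In a spatially homogeneous plasma, the distribution $f_t(v)$ of the velocities
$v\in\rr^3$ obeys the Landau equation with a Coulomb potential. For a suitable
unit of time, it reads
\begin{equation}\label{landau}
\partial_tf=Q(f,f),\qquad
Q(g,f)=\dv\big(A[g]\nabla f-B[g]f\big)=A[g]:D^2f+gf,
\end{equation}
where $A[g]=a*g$, $B[g]=b*g$ and
$$
a(z)=\frac{|z|^2I-z\otimes z}{8\pi|z|^3},\qquad
b(z)=\dv a(z)=-\frac{z}{4\pi|z|^3}.
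$$
Mass, momentum and energy are conserved, and the entropy $\int f\log f$ decreases.
The equilibria are the translates of the Maxwellians
$\cM_{\mu,\theta}(v)=\mu(2\pi\theta)^{-3/2}e^{-|v|^2/(2\theta)}$.

Existence is by now well understood. Arsen'ev-Peskov \cite{ap} built local bounded
solutions, and Villani \cite{v} built global weak solutions for all data with finite
mass, energy and entropy. Guillen-Silvestre \cite{gs} proved that smooth solutions
never blow up. Their result was extended to rough data in \cite{ggl,ji,dggl}, and Xu
\cite{xu} recently bounded $\|f_t\|_\infty$, for $t>0$, in terms of mass, energy and
entropy only.

Less is known about uniqueness. Following his work with Gu\'erin \cite{fg} on less
singular potentials, Fournier \cite{f} proved it among solutions such that
$\int_0^T\|f_t\|_\infty dt<\infty$. In suitably weighted spaces, it was then obtained
in $L^p$ with $p>3/2$ by Chern-Gualdani \cite{cg} and Golding-Gualdani-Loher
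\cite{ggl}, at the level of $H^{-1/2}$ by He-Ji-Luo \cite{hjl}, and in $L^{3/2}$ by
Gualdani-Sun \cite{gsun}. Tabary \cite{t} proved a weak-strong uniqueness theorem.
All these results stop at the scaling of $L^{3/2}$, for which $\|f_t\|_\infty$ is at
most of order $1/t$. Past this threshold, the term $f^2$ in \eqref{landau} is stronger
than the diffusion produced by the bulk of the plasma, and the Gronwall factor
$\exp(C\int_t^1\|f_s\|_\infty ds)$ beats every power of $t$.

Our aim is to prove uniqueness for data with the strongest singularity that a finite
measure can have. We allow finitely many Dirac masses, that is, cold beams, on top of
a bounded density. This covers two classical problems of plasma physics, the
relaxation of two cold beams and the slowing down of a cold beam in a Maxwellian
plasma. We will see that $\|f_t\|_\infty$ is then of order $t^{-3/2}$, so that the
above factor is $\exp(Ct^{-1/2})$. We know of no earlier uniqueness result for
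\eqref{landau} which allows a Dirac mass.

We do not settle uniqueness for all data with finite entropy, which remains open.
Also, as in \cite{f}, our solutions are required to satisfy an upper bound near $t=0$.
We prove that the solution obtained from warm beams satisfies it.

The proof has three ingredients. First, friction pulls the tail of a beam back
towards its center, which makes every integrable power tail a supersolution. Second,
a beam is so dense that its own collisions keep it close to a Maxwellian. Third, we
estimate the difference of two solutions in a weighted $L^2$ space, in such a way that
the collision rate $t^{-3/2}$ produces growth only through five moments per beam.
These moments are almost conserved, and the estimate closes.

The model for this strategy is the uniqueness theorem of Gallagher-Gallay \cite{gg}
for the planar Navier-Stokes equation with a measure as initial vorticity, which rests
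on the stability of the Oseen vortex \cite{gw}. A Dirac mass is critical there, whereas
it is supercritical here. We use the coercivity of the linearized Landau operator,
due to Degond-Lemou \cite{dl} and Guo \cite{guo}. Our weights are a variant of the
passage from Gaussian to polynomial weights of Carrapatoso-Mischler \cite{cm}.
Polynomial barriers for the Landau equation appear in \cite{css,ghs}.

\section{Main result}

We write $\la v\ra=(1+|v|^2)^{1/2}$ and $W(v)=\la v\ra^{-12}$. In the whole paper,
\begin{equation}\label{data}
f_0=\sum_{i=1}^n\mu_i\delta_{u_i}+g_0,\qquad 0\le g_0\le CW,
\end{equation}
where $n\ge1$, $\mu_i>0$, the points $u_i\in\rr^3$ are distinct and $g_0$ is measurable.
We exclude the case of a single Dirac mass ($n=1$ and $g_0=0$). Thus
$$
\theta_i=\frac1{6\pi}\int_{\rr^3\setminus\{u_i\}}\frac{f_0(dv)}{|v-u_i|}
=\frac23\tr A[f_0-\mu_i\delta_{u_i}](u_i)\in(0,\infty).
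$$
For $t>0$ and $q>3$, we set $z_i=v-u_i$, $y_i=z_i/\sqrt t$ and
$$
M_i=t^{-3/2}\cM_{\mu_i,\theta_i}(y_i),\quad M=\sum_iM_i,\qquad
P^{(q)}_i=t^{-3/2}\la y_i\ra^{-q},\quad P^{(q)}=\sum_iP_i^{(q)}.
$$
We abbreviate $P_i=P_i^{(12)}$ and $P=P^{(12)}$.

\begin{defi}
A smooth nonnegative solution $f$ of \eqref{landau} on $(0,T]\times\rr^3$ is
admissible if $f_t\to f_0$ weakly as $t\to0$ and if, for some $K>0$ and some $q>3$,
\begin{equation}\label{env}
f\le K\big(P^{(q)}+W\big).
\end{equation}
\end{defi}

The condition $q>3$ only says that the right-hand side has bounded mass as $t\to0$.

We also consider warm beams. Fix $K_2\ge0$ and functions $g^\e\in C_c^\infty$ with
$0\le g^\e\le K_2W$ and $g^\e\to g_0$ in $L^1$ as $\e\to0$, taking $K_2=0$ if $g_0=0$.
Let $f^\e$ be the solution of \eqref{landau} starting from
$$
f_0^\e(v)=\sum_i\cM_{\mu_i,\e}(v-u_i)+g^\e(v).
$$

\begin{thm}\label{mr}
Let $f_0$ be as in \eqref{data}.

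\noindent(i) For every $T>0$, there is at most one admissible solution on $(0,T]$.

\noindent(ii) There is a solution $f$ on $(0,\infty)$ which is admissible, with $q=12$,
on every $(0,T]$. As $\e\to0$, $f^\e\to f$ locally uniformly on $(0,\infty)\times\rr^3$.

\noindent(iii) As $t\to0$,
$$
t^{3/2}\|f_t-M(t)\|_\infty\to0\qquad\hbox{and}\qquad\|f_t-M(t)-g_0\|_{L^1}\to0.
$$
\end{thm}

If the $i$-th beam were made of test particles, it would spread like a Gaussian with
covariance $2tA[f_0-\mu_i\delta_{u_i}](u_i)$, which is in general anisotropic. For two
cold beams, this matrix is even degenerate. By (iii), the collisions inside the beam
erase the anisotropy, and only the trace survives.

Besides classical parabolic theory, we use the following four results.

\smallskip\noindent(F) Two nonnegative weak solutions on $[0,T]$, with bounded mass and
energy, with $\int_0^T\|f_t\|_\infty dt<\infty$ and with the same initial condition,
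are equal \cite{f}.

\smallskip\noindent(GS) The solution $f^\e$ is global and smooth, and belongs to the
Schwartz class locally uniformly in time \cite{gs}.

\smallskip\noindent(X) A smooth rapidly decaying solution with mass $1$, momentum $0$,
second moment $3$ and initial entropy at most $H$ satisfies
$\sup_{[\tau,T]}\|f_t\|_\infty\le C(H,\tau,T)$ for $0<\tau<T$ \cite[Theorem 1.1]{xu}.
This is only used to reach large times in (ii).

\smallskip\noindent(G) Let $\cM=\cM_{\mu,\theta}$ and let
$\mathcal I=\{1,y^1,y^2,y^3,|y|^2\}$ be the set of collision invariants.
The coercivity estimate of \cite{guo} gives $c,C>0$ such that, if $\phi$ and $\nabla\phi$
have polynomial growth,
$$
\int\phi\,\big[Q(\cM,\cM\phi)+Q(\cM\phi,\cM)\big]
\le-c\int\cM\la y\ra^{-1}\phi^2+C\sum_{\psi\in\mathcal I}\Big(\int\cM\phi\psi\Big)^2 .
$$

Section \ref{prel} describes a single solution at small times. Section \ref{ineq}
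compares two solutions, and Theorem \ref{mr} is deduced in Section \ref{concl}.

\section{Preliminaries}\label{prel}

For $t\in(0,1]$, we set
$$
d=\min_i|z_i|,\qquad r_i=\sqrt t\,\la y_i\ra=(t+|z_i|^2)^{1/2},\qquad
r=\min_ir_i,\qquad Y=r/\sqrt t.
$$
Then $d\le r\le C\la v\ra$, and $P^{(q)}$ is comparable to $t^{-3/2}Y^{-q}$. We put
$\iota=1$ if $g_0\ne0$ and $\iota=0$ otherwise. For a symmetric matrix $A$, we write
$A(\xi,\xi)=\xi\cdot A\xi$. For $\varphi\in C^2_c$, solutions satisfy
\begin{gather}
\frac d{dt}\int f\varphi=\iint f(v)f(w)S\varphi(v,w)\,dvdw,\label{weak}\\
S\varphi(v,w)=\tfrac12a(v-w):\big(D^2\varphi(v)+D^2\varphi(w)\big)
+b(v-w)\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big).\nonumber
\end{gather}
We have $|S\varphi|\le C\|D^2\varphi\|_\infty|v-w|^{-1}$. Moreover $S\varphi(v,w)=0$ if,
for some $\psi\in\mathcal I$, $\varphi=\psi(\cdot-u_i)$ near both $v$ and $w$.

We treat admissible solutions and warm beams together. Fix $K>0$ and $q\in(3,12]$.
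A \emph{$K$-solution} is a solution on some interval $(t_0,T]\subset(0,1]$ which satisfies
\eqref{env} and is of one of two kinds: either $t_0=0$ and $f$ is admissible, or
$t_0=\e>0$ and $f_t=f^\e_{t-\e}$. The constants $c,C>0$ may depend on $f_0$, $K$ and $q$.
The words ``for small $t$'' and the symbol $o(1)$ refer to $t\to0$, uniformly over all
$K$-solutions. Note that $t_0\le t$.

\begin{lem}\label{coef}
A $K$-solution satisfies $\int f_t\varphi=\int\varphi\,df_0+o(1)$ for each
$\varphi\in C_c$. For small $t$,
\begin{gather}
f\le Cr^{-3},\qquad|A[f]|\le Cr^{-1},\qquad|B[f]|+|\nabla A[f]|\le Cr^{-2},\label{up}\\
\tr A[f]\ge cr^{-1},\qquad A[f]\ge\lambda I,\quad\hbox{where}\quad
\lambda=c\big(tr^{-3}+\iota\la v\ra^{-3}\big).\label{low}
\end{gather}
\end{lem}

\begin{proof}
For $k>3$ and $j=1,2$, we have $\int\la w\ra^{-k}|y-w|^{-j}dw\le C\la y\ra^{-j}$.
Together with \eqref{env}, this gives \eqref{up}. By \eqref{weak},
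$|\frac d{dt}\int f\varphi|\le C\|D^2\varphi\|_\infty t^{-1/2}$ for $\varphi\in C^2_c$,
whence the first claim.

For small $\delta>0$, the mass of $f_t$ in $\{L\sqrt t\le|z_i|\le\delta\}$ is at most
$CL^{3-q}+C\delta^3+o(1)$. So there is $L$ such that, for small $t$, the mass of $f_t$
in $\{|y_i|\le L\}$ is at least $\mu_i/2$. The bound on the trace follows.

Next, for a unit vector $\xi$,
$$8\pi\,a(y-w)(\xi,\xi)=\operatorname{dist}(w,y+\rr\xi)^2|y-w|^{-3}.$$
If a function $G\ge0$ is bounded by $C$ on a fixed ball and has mass at least $c$ there,
half of this mass lies at distance at least $c'$ from any given line. Hence
$A[G](y)\ge c''\la y\ra^{-3}I$. We apply this to $t^{3/2}f_t(u_i+\sqrt t\,\cdot)$, which
gives $A[f]\ge ctr_i^{-3}I$. If $g_0\neq0$, we also apply it to $f_t$, on a ball which is
charged by $g_0$ and lies at positive distance from the beams.
\end{proof}

Given $f$, we set $\cH\Phi=\partial_t\Phi-Q(f,\Phi)$. Power tails are supersolutions.

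\begin{lem}\label{bar}
For each $k>3$ there is $R$ such that, for any $K$-solution and small $t$,
$$
\cH P^{(k)}\ge\Big(\frac c{r^3}+\frac{k-3}{4t}-Ct^{-3/2}\indiq_{\{Y\le R\}}\Big)P^{(k)},
\qquad\cH W\ge-(Ct^{-1/2}+f)W.
$$
\end{lem}

\begin{proof}
The second bound follows from \eqref{up}. Since $P^{(k)}_i=t^{(k-3)/2}r_i^{-k}$,
$$
\frac{\cH P_i^{(k)}}{P_i^{(k)}}=\frac{k-3}{2t}-\frac k{2r_i^2}
+k\frac{\tr A[f]}{r_i^2}-k(k+2)\frac{A[f](z_i,z_i)}{r_i^4}-f.
$$
This is always at least $-Ct^{-3/2}$, which settles the region $Y\le R$.

Fix $v$ and an index $i$ such that $r_i=r$. For $j\neq i$ we have $r_j\ge c$, so the
$j$-th ratio is at least $(k-3)/(2t)-Ct^{-1/2}-f$. To treat the $i$-th one, write
$f=f'+f''$ with $f'=\min(f,KP_i^{(q)})$. Then $|A[f''](v)|\le C$. Since
$z_i\times(v-w)=(w-u_i)\times(v-w)$, we have, with $\alpha=\min(1,(q-3)/2)$,
$$
8\pi\,a(v-w)(z_i,z_i)\le\frac{\min(|z_i|,|w-u_i|)^2}{|v-w|}
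\le\frac{r^{2-\alpha}|w-u_i|^\alpha}{|v-w|}.
$$
As $q-\alpha>3$, this gives $A[f'](z_i,z_i)\le CrY^{-\alpha}$. Finally,
$f\le Cr^{-3}Y^{-\alpha}+C$ and $P^{(k)}_i\ge P^{(k)}/n$. Using \eqref{low} and summing,
$$
\frac{\cH P^{(k)}}{P^{(k)}}\ge\frac1t\Big(\frac{k-3}2-CY^{-2}-C\sqrt t\Big)
+\frac{c-CY^{-\alpha}}{r^3}.
$$
It remains to take $R$ large and $t$ small.
\end{proof}

\begin{lem}\label{comp}
(i) An admissible solution satisfies $f\le C(P+W)$ for small $t$.

\noindent(ii) Let $R$ be given by Lemma \ref{bar} with $k=12$, and let $K_1,K_2\le K$.
Consider a $K$-solution with $t_0>0$ such that $f\le K_1P$ on $\{Y\le R\}$ and
$f\le K_1P+K_2W$ at time $t_0$. Then $f\le2(K_1P+K_2W)$ for small $t$.
\end{lem}

\begin{proof}
For (i), we may assume $q\le12$. Fix $q'\in(3,q)$, and take $R$ as in Lemma \ref{bar} for
both $k=12$ and $k=q'$. Choose $K_1$ so that $f\le K_1P$ on $\{Y\le R\}$, use the value $K$
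for both $K_2$ and $K_3$, and let $t_1>0$ be arbitrary. For (ii), take $K_3=0$ and $t_1=t_0$.
In both cases, set
$$
\Psi=e^{\beta\sqrt t}\Big(K_1P+K_2W+K_3(t_1/t)^{(q'-3)/4}P^{(q')}\Big),\qquad t\ge t_1.
$$
Then $f<\Psi$ at time $t_1$ and on $\{Y\le R\}$. Also $f/\Psi\to0$ as $|v|\to\infty$,
locally uniformly in time.

At a first contact point, we would have $Y>R$, $f=\Psi$ and $\cH\Psi\le0$. But if
$e^{\beta\sqrt t}\le2$, Lemma \ref{bar} gives at this point
$$
\cH\Psi\ge\frac\beta{2\sqrt t}\Psi-e^{\beta\sqrt t}K_2(Ct^{-1/2}+\Psi)W
\ge\Big(\frac{\beta-2C}{2\sqrt t}-2K\Big)\Psi,
$$
which is positive for $\beta=2C+4K+1$. Thus $f\le\Psi$ for small $t$. This proves (ii),
and (i) follows by letting $t_1\to0$.
\end{proof}

From now on we take $q=12$. We also set $\rho=\rho(t)=t^{3/10}$. Since
$s^{-3/5}P_i(s)\le s^{39/10}|z_i|^{-12}$,
\begin{equation}\label{out}
s^{-3/5}P(s,v)\le CW(v)\qquad\hbox{if }s\le t\hbox{ and }d\ge\rho(t)/2.
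\end{equation}
The next two lemmas control the gradient.

\begin{lem}\label{bern}
Let $f$ be admissible, with $f\le C(P+\iota'W)$ and $\iota'\in\{0,1\}$. For small $t$,
$$|\nabla f|\le Ct^{-1/2}Y^{3/2}(P+\iota'W).$$
If $g_0\neq0$, we also have $|\nabla f|\le Ct^{-1/2}Y^{3/2}P+Cr^{-2}$ on $\{d\le\rho\}$.
\end{lem}

\begin{proof}
We use Bernstein's method in the cylinder $\mathcal C=[t-\tau,t]\times B(v,r/2)$, where
$\tau=\min(t/2,r^3)$. In $\mathcal C$, the quantities $r$, $\lambda$, $P$ and $W$ are
comparable to their values at $(t,v)$, which we use as constants. Let
$\mathcal P=\partial_t-A[f]:D^2$ and $\Lambda=\lambda^{-1}r^{-4}+t^{-1}$. As
$\lambda\le C/r$, we have $r^{-3}+\tau^{-1}\le C\Lambda$. By Lemma \ref{coef},
$$
\mathcal Pf^2\le-c\lambda|\nabla f|^2+Cr^{-3}f^2,\qquad
\mathcal P|\nabla f|^2\le-\sum_kA[f](\nabla\partial_kf,\nabla\partial_kf)
+C\Lambda|\nabla f|^2.
$$
Take a standard cutoff $\zeta$, equal to $1$ at $(t,v)$ and vanishing on the parabolic
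boundary of $\mathcal C$. Then $\mathcal P(\zeta^2|\nabla f|^2)\le C\Lambda|\nabla f|^2$.
For $C'$ large, $Z=\zeta^2|\nabla f|^2+C'\Lambda\lambda^{-1}f^2$ thus satisfies
$\mathcal PZ\le Cr^{-3}Z$. Since $\tau\le r^3$, the maximum principle yields
$$|\nabla f(t,v)|^2\le C\Lambda\lambda^{-1}\sup_{\mathcal C}f^2.$$
Now $\lambda\ge ctr^{-3}$ gives $\Lambda\lambda^{-1}\le Ct^{-1}Y^3$. If $g_0\ne0$ and
$d\le\rho$, then $\lambda\ge c$ and $r^4\le Ct$, so that
$\Lambda\lambda^{-1}\le Cr^{-4}$ as well.
\end{proof}

\begin{lem}\label{ener}
If $f$ is admissible, then $f_t\to g_0$ in $L^2_{loc}(\rr^3\setminus\{u_1,\dots,u_n\})$
as $t\to0$. If $g_0\neq0$, the function
$$
N(t)=\int_{d\ge\rho(t)}d^{-8/3}\la v\ra^{16}|\nabla f_t|^2dv
$$
is integrable near $t=0$.
\end{lem}

\begin{proof}
If $g_0=0$, the convergence holds because $f_t$ is nonnegative, locally bounded away from
the beams, and tends weakly to $0$ there.

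Assume $g_0\ne0$. Multiplying $\la v\ra^{19}\sum_i|z_i|^{-8/3}$ by a cutoff, we get a smooth
function $w\ge0$ which is unchanged for $d\ge\rho$, vanishes for $d\le\rho/2$, and satisfies
$$|D^jw|\le C\la v\ra^{19}d^{-8/3-j}\quad(j\le2),\qquad
|\partial_tw|\le Ct^{-1}\rho^{-8/3}\indiq_{\{d\le\rho\}}.$$
Integrating by parts, which Lemma \ref{bern} allows, we find
$$
\frac d{dt}\int wf^2+2\int wA[f](\nabla f,\nabla f)
=\int f^2\big(\partial_tw+A[f]:D^2w+2B[f]\cdot\nabla w+fw\big).
$$
By \eqref{out}, $f\le CW$ on the support of $w$. So $\int wf^2\le C$, and by \eqref{up}
the right-hand side is at most $Ct^{-1}\rho^{1/3}+C\rho^{-8/3}\le Ct^{-9/10}$. With
\eqref{low}, this shows that $N$ is integrable.

Locally away from the beams and up to $t=0$, we deduce that $f\in L^2_tH^1_v$, and then
$\partial_tf\in L^2_tH^{-1}_v$ by \eqref{landau}. Hence $f$ is continuous up to $t=0$ with
values in $L^2_{loc}$. Its initial value is its weak limit $g_0$.
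\end{proof}

We now localize the conservation laws around a beam. Fix a radial $\chi\in C^\infty_c(B(0,2))$
with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Given a small $t$, an index $i$ and an
invariant $\psi\in\mathcal I$ of degree $j$, we put
\begin{equation}\label{phi}
\varphi(v)=\chi(z_i/\rho)\psi(z_i),\qquad U_l=B(u_l,\rho/2),\qquad U=\bigcup_lU_l.
\end{equation}
Here $\rho=\rho(t)$ is frozen, so that $\varphi$ does not depend on the running time $s\le t$.

\begin{lem}\label{inv}
Let $j\in\{1,2\}$, $s\le t$ and $0\le g\le C(P(s)+W)$. Set
$\zeta(w)=\int g(v)S\varphi(v,w)dv$. Then $|\zeta|\le C\rho^{j-2}/d$ everywhere, and
$|\zeta|\le C$ on $U$. If $j=2$, the oscillation of $\zeta$ on each $U_l$ is at most
$C\rho$, and
$$\zeta=\tr A[g\indiq_{\{|z_i|>2\rho\}}](u_i)+O(\rho)\quad\hbox{on }U_i.$$
\end{lem}

\begin{proof}
The first bound follows from $|S\varphi|\le C\rho^{j-2}|v-w|^{-1}$. Recall from \eqref{out}
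that $g$ is bounded outside $U$.

Let $w\in U_i$. The points $v$ with $|z_i|<\rho$ do not contribute to $\zeta(w)$, and those
with $\rho\le|z_i|\le2\rho$ contribute $O(\rho^j)$. The other ones contribute
$$\tfrac12A[g'](w):D^2\psi+B[g'](w)\cdot\nabla\psi(w-u_i),\qquad
g'=g\indiq_{\{|z_i|>2\rho\}}.$$
Since $A[g']$, $\nabla A[g']$ and $B[g']$ are bounded on $U_i$, the claims on $U_i$ follow.

If $w\in U_l$ with $l\ne i$, then $\varphi$ vanishes near $w$, and $v-w$ stays away from $0$
on the support of $\varphi$. So
$|\zeta|+|\nabla\zeta|\le C\int g(|D^2\varphi|+|\nabla\varphi|)\le C$ on $U_l$.
\end{proof}

We can now show that the beams are almost Maxwellian.

\begin{prop}\label{therm}
Fix $L,s_0>0$. For a $K$-solution and $t\ge t_0+s_0t_0^{3/2}$,
$$
\big\|t^{3/2}f_t(u_i+\sqrt t\,\cdot)-\cM_{\mu_i,\Theta}\big\|_{C^1(B(0,L))}=o(1),
\qquad\hbox{where}\quad\Theta=\theta_i+(1-\theta_i)\frac{t_0}t.
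$$
\end{prop}

\begin{proof}
{\it Step 1.} With $\varphi$ as in \eqref{phi}, we check that for all $t>t_0$,
\begin{equation}\label{mom}
t^{-j/2}\int f_t\varphi=\int\cM_{\mu_i,\Theta}\,\psi+o(1).
\end{equation}
By Lemma \ref{coef} and \eqref{out}, the mass of $f_s$ in $U_i$ is $\mu_i+o(1)$, uniformly in
$s\le t$. This settles the case $j=0$.

Let $j\ge1$ and apply \eqref{weak} at time $s$. The pairs $(v,w)\in U_i\times U_i$ do not
contribute. A pair with no point in $U_i$ contributes only if it has a point in
$B(u_i,2\rho)\setminus U_i$. This set has mass $O(\rho^3)$, and the Newtonian potential of
$f_s\indiq_{U_i^c}$ is bounded on it. Hence, with $g=f_s$ in Lemma \ref{inv},
$$\frac d{ds}\int f_s\varphi=2\int_{U_i}f_s\zeta+O(\rho^{j+1}).$$
For $j=1$, this is $O(1)$, and the initial value of $\int f_s\varphi$ is $O(\rho^4)$.
For $j=2$, Lemmas \ref{coef} and \ref{inv} show that it equals
$$2\mu_i\tr A[f_0-\mu_i\delta_{u_i}](u_i)+o(1)=3\mu_i\theta_i+o(1),$$
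and the initial value is $3\mu_it_0+o(t)$. We get \eqref{mom} by integrating over $(t_0,t)$.

{\it Step 2.} Consider a sequence of $K$-solutions $f^m$, with initial times $t_0^m$, and
times $t_m\to0$ as in the statement. It suffices to prove the convergence along a
subsequence, so we may assume that $\Theta$ has a limit $\bar\Theta$. The functions
$$G_m(s,y)=t_m^{3/2}f^m\big(t_m+t_m^{3/2}s,\,u_i+t_m^{1/2}y\big)$$
solve \eqref{landau} for $s\in(s_m,0]$, where $s_m=(t_0^m-t_m)t_m^{-3/2}$. We may also assume
that $s_m\to s_-\in[-\infty,-s_0]$.

By Lemma \ref{coef}, on compact sets $G_m$ is bounded, and $A[G_m]$ is bounded, Lipschitz in
$y$ and elliptic, uniformly in $m$. By interior Schauder estimates, which need no
regularity in time \cite{br}, a subsequence converges locally uniformly on
$(s_-,0]\times\rr^3$, together with two $y$-derivatives, to some $G$ with
$0\le G\le C\la y\ra^{-12}$. The terms $W$ and $P_l$, $l\ne i$, of \eqref{env} contribute
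$O(t_m^{1/2})$ to $A[G_m]$ on compact sets. So $G$ solves \eqref{landau}. By \eqref{mom} and
\eqref{env}, $G(s)$ has the same mass, momentum and energy as $\cM=\cM_{\mu_i,\bar\Theta}$
for every $s$. We have to show that $G(0)=\cM$.

{\it Step 3.} If $s_->-\infty$, then $t_0^m/t_m\to1$, $\bar\Theta=1$ and $G_m(s_m)\to\cM$
locally uniformly. As $\frac d{ds}\int G_m\xi$ is bounded for each $\xi\in C^2_c$, $G$ is a
bounded weak solution starting from $\cM$. Thus $G=\cM$ by (F).

If $s_-=-\infty$, we use the entropy $H(s)=\int G\log G$, which is bounded. The strong
maximum principle gives $G>0$. Multiplying the equation by $\chi(y/\ell)(1+\log G)$ and
letting $\ell\to\infty$, we get the $H$-theorem $H'=-D(G)$, where
$$
D(G)=\frac12\iint G(y)G(w)\,a(y-w)(\xi,\xi)\,dydw,\qquad
\xi=\nabla\log G(y)-\nabla\log G(w).
$$
So $D(G(\sigma_k))\to0$ for some $\sigma_k\to-\infty$. As in Step 2, a subsequence of
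$G(\sigma_k+\cdot)$ converges to a solution $G_\infty$, which is positive and has the moments
of $\cM$. By Fatou's lemma $D(G_\infty(0))=0$, so $G_\infty(0)$ is a Maxwellian and equals
$\cM$. Therefore $H(0)\le\lim H(\sigma_k)=\int\cM\log\cM$. But $\cM$ is the only minimizer
of the entropy with given mass, momentum and energy. Hence $G(0)=\cM$.
\end{proof}

\section{An integral inequality}\label{ineq}

In this section, $f$ and $\tf$ are two admissible solutions with the same initial
condition, and we assume that
\begin{equation}\label{ref}
\tf\le C(P+\iota W)\quad\hbox{for small }t.
\end{equation}
By Lemma \ref{comp}, this is a restriction only if $g_0=0$. For $\kappa\in(0,1]$, we set
$$
\Gamma=t^{-3/5},\qquad\omega_i=\Gamma(M_i+\kappa P_i),\qquad\omega=W+\sum_i\omega_i .
$$
We measure the difference $h=f-\tf$ by
$$
\cE(t)=\int\frac{h_t^2}{\omega},\qquad X(t)=\sup_{0<s\le t}\cE(s).
$$
By Lemma \ref{comp}, $h^2/\omega\le C_\kappa(t^{3/5}P+W)$. So $X$ is finite, and Lemma \ref{ener}
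shows that
\begin{equation}\label{zero}
\lim_{t\to0}\cE(t)=0.
\end{equation}

\begin{thm}\label{fonda}
There are $\kappa>0$, $T>0$ and a nonnegative function $\gamma\in L^1(0,T)$ such that
$$X(t)\le\int_0^t\gamma(s)X(s)\,ds\qquad\hbox{for all }t\in(0,T].$$
\end{thm}

Write $h=\omega\phi$. We split $h=h_0+\sum_ih_i$, where $h_0=W\phi$ and $h_i=\omega_i\phi$.
The moments of the parts $h_i$ are measured by
$$p(t)=\sum_{i=1}^n\sum_{\psi\in\mathcal I}\Big|\int h_i\,\psi(y_i)\,dv\Big|.$$
The Cauchy-Schwarz inequality only gives $p^2\le C\Gamma X$. The conservation laws remove
the factor $\Gamma$, and this gain is the key point.

\begin{prop}\label{gain}
For small $t$, $p(t)^2\le CX(t)$.
\end{prop}

We postpone the proof of this proposition to the end of the section.

\begin{proof}[Proof of Theorem \ref{fonda}]
We have $\partial_th=Q(f,h)+Q(h,\tf)$. For fixed $t>0$, $\phi$ is bounded and
$|\nabla\phi|\le C_t\la v\ra^{3/2}$ by Lemma \ref{bern}. We may therefore integrate by
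parts, and we get
$$
\cE'=-2\int\omega A[f](\nabla\phi,\nabla\phi)-\int\phi^2\cH\omega+2\int\phi\,Q(h,\tf).
$$
With $e=\tf-M$, this reads $\cE'=-2\cD+I_1+I_2+I_3+I_4$, where
\begin{align*}
\cD&=\int(\kappa\Gamma P+W)A[f](\nabla\phi,\nabla\phi),\\
I_1&=\sum_i\Big(-2\Gamma\int M_iA[M_i](\nabla\phi,\nabla\phi)+2\int\phi\,Q(h_i,M_i)\Big)
-\kappa\int\phi^2\cH(\Gamma P),\\
I_2&=-\sum_i\Big(2\Gamma\int M_iA[f-M_i](\nabla\phi,\nabla\phi)
+\int\phi^2\cH(\Gamma M_i)\Big)-\int\phi^2\cH W,\\
I_3&=2\sum_i\int\phi\,Q(h-h_i,M_i),\qquad\qquad I_4=2\int\phi\,Q(h,e).
\end{align*}
We also introduce
$$
\cS=\int PY^{-3}\phi^2,\qquad\cS'=\sum_i\int M_i\la y_i\ra^{-1}\phi^2,\qquad
\eta^2=\Gamma^2\cS,
$$
so that $\Gamma t^{-3/2}\cS=t^{-9/10}\eta^2$.

{\it Step 1: the term $I_1$.} In this step, the constants do not depend on $\kappa$.
Since $Q(M_i,M_i)=0$, we have
$\int\phi\,Q(M_i,M_i\phi)=-\int M_iA[M_i](\nabla\phi,\nabla\phi)$.
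The $i$-th bracket in $I_1$ is thus
$$
2\Gamma\int\phi\,\big[Q(M_i,M_i\phi)+Q(M_i\phi,M_i)\big]
+2\kappa\Gamma\int\phi\,Q(P_i\phi,M_i).
$$
We apply (G) to the first integral, in the variable $y_i$, which produces a factor $t^{-3/2}$.
The moments in (G) are
$$\int M_i\phi\,\psi(y_i)=\Gamma^{-1}\int h_i\psi(y_i)-\kappa\int P_i\phi\,\psi(y_i)
=O(\Gamma^{-1}p+\kappa\sqrt{\cS}),$$
by the Cauchy-Schwarz inequality and because $\int\la y\ra^{-9}\psi^2dy<\infty$.

For the second integral, the same inequality gives $|A[P_i\phi]|\le Ct^{-1/2}\sqrt\cS$ and
$\int|\phi||D^2M_i|\le Ct^{-1}\sqrt{\cS'}$. Hence
$$\int\phi\,Q(P_i\phi,M_i)\le Ct^{-3/2}(\sqrt{\cS\cS'}+\cS').$$
Finally, by Lemma \ref{bar} with $k=12$, and since $9/4>3/5$,
$$\cH(\Gamma P)\ge\Gamma t^{-3/2}(cY^{-3}-C\indiq_{\{Y\le R\}})P.$$
As $\int_{Y\le R}P\phi^2\le C\cS'$, we have shown that
$$
I_1\le\Gamma t^{-3/2}\Big(-c\cS'-c\kappa\cS+C\kappa(\cS'+\sqrt{\cS\cS'})
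+C\kappa^2\cS+C\Gamma^{-2}p^2\Big).
$$
We fix $\kappa$ so small that the first two terms absorb the next two. From now on, constants
may depend on $\kappa$. By Proposition \ref{gain},
\begin{equation}\label{I1}
I_1\le t^{-9/10}(-c\eta^2+CX).
\end{equation}
Note also that $\eta^2\le C\Gamma\cE$.

{\it Step 2: the term $I_2$.} The function $t^{1/2}|A[f-M_i]|+t^{3/2}|f-M_i|$ is bounded.
By Proposition \ref{therm} and \eqref{env}, it tends to $0$ uniformly on each set
$\{|y_i|\le L\}$. Using the Gaussian decay of $M_i$, we deduce that
$$
\big(t^{1/2}|A[f-M_i]|+t^{3/2}|f-M_i|\big)\la y_i\ra^{5}M_i\le o(1)P_i.
$$
Recalling \eqref{low}, we get $M_i|A[f-M_i]|\le o(1)\lambda P$. Since
$Q(f,M_i)=Q(f-M_i,M_i)$ and $|\partial_tM_i|+|D^2M_i|\le Ct^{-1}\la y_i\ra^2M_i$, we also get
$$|\cH(\Gamma M_i)|\le o(1)\Gamma t^{-3/2}PY^{-3}.$$
Last, $-\cH W\le Ct^{-1/2}\omega$ by Lemma \ref{bar}. Therefore
\begin{equation}\label{I2}
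I_2\le o(1)\cD+o(t^{-9/10})\eta^2+Ct^{-1/2}\cE.
\end{equation}

{\it Step 3: the fields created by $h$.} The function $H_i(y)=t^{3/2}h_i(u_i+\sqrt t\,y)$
satisfies $\int H_i^2\la y\ra^9dy\le C\eta^2$. By the Cauchy-Schwarz inequality,
$|A[H_i](y)|\le C\eta\la y\ra^{-1}$. For $|y|\ge2$, we have more precisely
$$
\Big|A[H_i](y)-a(y)\int H_i\Big|\le\int|a(y-w)-a(y)||H_i(w)|\,dw\le C\eta|y|^{-2}.
$$
Indeed, $|a(y-w)-a(y)|\le C|w||y|^{-2}$ if $|w|\le|y|/2$, and the other points $w$ contribute
$O(\eta|y|^{-4})$. Moreover, $\|B[H_i]\|_2\le C\|H_i\|_{6/5}\le C\eta$ by the
Hardy-Littlewood-Sobolev inequality.

Since $\int h_0^2/W\le\cE$, we get in the same way $|A[h_0]|\le C\sqrt\cE\,\la v\ra^{-1}$ and
$\|B[h_0]\|_2^2\le C\cE$. We return to the variable $v$ and use that
$|\int H_i|\le p\le C\sqrt X$. This gives $|A[h_i]|\le C\eta/r_i$ and
\begin{equation}\label{field}
|A[h]|^2\le C\Big(\frac X{r^2}+\frac{t\eta^2}{r^4}\Big),\qquad
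\|B[h]\|_2^2\le C(t^{-1/2}\eta^2+\cE).
\end{equation}

{\it Step 4: the term $I_3$.} If $l\neq i$, then $r_i+r_l\ge c$, whence
$r_l^{-1}\le C\la y_i\ra$. So $|A[h-h_i]|\le C(\eta+\sqrt\cE)\la y_i\ra$ by Step 3, and
$$
\int|\phi||A[h-h_i]||D^2M_i|\le C(\eta+\sqrt\cE)\,t^{-1}\sqrt\cS\le Ct^{-2/5}(\eta^2+\cE).
$$
Similarly $P_l\le r_l^{-3}\le C\la y_i\ra^3$, so that $(\omega-\omega_i)M_i\le C\omega$ and
$\int\phi(h-h_i)M_i\le C\cE$. Thus
\begin{equation}\label{I3}
I_3\le Ct^{-2/5}(\eta^2+\cE).
\end{equation}

{\it Step 5: the term $I_4$.} Integrating by parts and using \eqref{low},
$$
I_4\le\cD+C\int\frac{|B[h]|^2e^2+|A[h]|^2|\nabla e|^2}{\lambda\omega}.
$$
We use Proposition \ref{therm} where $Y$ is bounded, and \eqref{ref} and Lemma \ref{bern} where
$Y$ is large. This gives
\begin{align}
|e|&\le o(1)t^{-3/2}Y^{-10}+C\iota W,\nonumber\\
|\nabla e|&\le o(1)t^{-2}Y^{-10}+C\iota r^{-2}\indiq_{\{d\le\rho\}}
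+\iota|\nabla\tf|\indiq_{\{d>\rho\}}.\label{ge}
\end{align}
On the other hand,
$$\lambda\omega\ge ct^{-13/5}Y^{-15}+c\iota\la v\ra^{-15}.$$
Hence $e^2/(\lambda\omega)\le o(t^{-2/5})$ uniformly in $v$, and by \eqref{field},
$$\int\frac{|B[h]|^2e^2}{\lambda\omega}\le o(t^{-9/10})\eta^2+Ct^{-2/5}\cE.$$

We now bound the contributions of the three terms of \eqref{ge} to
$\int|A[h]|^2|\nabla e|^2/(\lambda\omega)$. As $|A[h]|^2\le C(X+\eta^2)t^{-1}Y^{-2}$, the
first one contributes at most
$$o(1)(X+\eta^2)\,t^{-12/5}\int Y^{-7}dv=o(t^{-9/10})(X+\eta^2).$$
For the two others, we may assume that $\iota=1$. On $\{d\le\rho\}$, we have $\lambda\ge c$
and $\omega\ge c\max(1,(r_*/r)^{12})$, where $r_*=t^{13/40}$. So the second term
contributes at most
\begin{align*}
C\int\Big(\frac X{r^6}+\frac{t\eta^2}{r^8}\Big)\min\Big(1,\frac{r^{12}}{r_*^{12}}\Big)dv
&\le C(Xr_*^{-3}+t\eta^2r_*^{-5})\\
&=C(t^{-39/40}X+t^{-5/8}\eta^2).
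\end{align*}
On $\{d>\rho\}$, we have $t\eta^2\le Ct^{2/5}\cE\le Cd^{4/3}X$, whence
$|A[h]|^2\le CXd^{-8/3}\la v\ra$. So the third term contributes at most $CN(t)X$, where $N$ is
the function of Lemma \ref{ener} for $\tf$. Altogether,
\begin{equation}\label{I4}
I_4\le\cD+o(t^{-9/10})\eta^2+C\big(t^{-39/40}+\iota N(t)\big)X.
\end{equation}

{\it Step 6.} We add \eqref{I1}, \eqref{I2}, \eqref{I3} and \eqref{I4}. For small $t$, the total
coefficients of $\cD$ and of $\eta^2$ in $\cE'$ are negative. Thus $\cE'\le\gamma X$, where
$\gamma=C(t^{-39/40}+\iota N)$ is integrable near $0$ by Lemma \ref{ener}. We integrate and use
\eqref{zero}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
Fix a small $t$ and an index $i$. Write $X=X(t)$, and let $\varphi$, $U_l$ and $U$ be as in
\eqref{phi}. For $s\le t$, we have $\int\omega(s)\le Cs^{-3/5}$, and $\omega(s)\le CW$ outside $U$
by \eqref{out}. The Cauchy-Schwarz inequality gives
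\begin{equation}\label{l1}
\|h_s\|_{L^1}\le Cs^{-3/10}\sqrt X,\qquad
\int_{U^c}|h_s|\Big(1+\frac1d\Big)\le C\sqrt X.
\end{equation}
The two solutions have the same initial condition and $S$ is symmetric. So by \eqref{weak}, for
$\xi\in C^2_c$,
\begin{equation}\label{dif}
\int h_s\xi=\int_0^s\!\!\iint(f_\tau+\tf_\tau)(v)\,h_\tau(w)\,S\xi(v,w)\,dvdwd\tau.
\end{equation}

{\it Step 1: mass.} Take a fixed $\xi$, equal to $1$ near $u_l$ and to $0$ near the other beams.
Then $\int(f_\tau+\tf_\tau)|S\xi|\,dv\le C\tau^{-1/2}$. By \eqref{l1} and \eqref{dif},
$$\Big|\int h_s\xi\Big|\le C\sqrt X\int_0^s\tau^{-4/5}d\tau\le C\sqrt X.$$
With the second part of \eqref{l1}, we obtain
\begin{equation}\label{mass}
\Big|\int_{U_l}h_s\Big|\le C\sqrt X\qquad\hbox{for all }l\hbox{ and all }s\le t.
\end{equation}

{\it Step 2: localized moments.} We claim that $|\int h_t\varphi|\le Ct^{j/2}\sqrt X$. For $j=0$,
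this follows from \eqref{mass} and \eqref{l1}. For $j\ge1$, \eqref{dif} reads
$\int h_t\varphi=\int_0^t\int h_s\zeta_s\,ds$, where $\zeta_s$ is the function of Lemma \ref{inv}
with $g=f_s+\tf_s$. If $j=1$, this lemma and \eqref{l1} give
$$\Big|\int h_t\varphi\Big|\le C\sqrt X\int_0^t(s^{-3/10}+\rho^{-1})\,ds\le Ct^{7/10}\sqrt X.$$
If $j=2$, then on each $U_l$ the function $\zeta_s$ is a bounded constant plus $O(\rho)$. Using
\eqref{mass} for the constant,
$$\Big|\int h_t\varphi\Big|\le C\sqrt X\int_0^t(1+\rho s^{-3/10})\,ds\le Ct\sqrt X.$$

{\it Step 3.} It remains to compare $\int h_t\varphi$ with
$\int h_i\psi(z_i)=t^{j/2}\int h_i\psi(y_i)$. On the support of $\varphi$, we have
$\omega-\omega_i\le C$. Therefore
$$\int|h-h_i||\varphi|\le C\rho^{j+3/2}\sqrt\cE.$$
Moreover,
$$
\int_{|z_i|\ge\rho}|h_i||z_i|^j\le\sqrt\cE\Big(\int_{|z_i|\ge\rho}\omega_i|z_i|^{2j}\Big)^{1/2}
\le C\big(t^{39/10}\rho^{2j-9}\big)^{1/2}\sqrt\cE.
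$$
The two factors are $t^{3j/10+9/20}$ and $t^{3j/10+3/5}$. Both are at most $t^{j/2}$, because
$j\le2$. With Step 2, this gives $|\int h_i\psi(y_i)|\le C\sqrt X$.
\end{proof}

\section{Conclusion}\label{concl}

\begin{proof}[Proof of Theorem \ref{mr}]
{\it Existence.} Choose $K_0$ such that $\cM_{\mu_i,\Theta}(y)\le K_0\la y\ra^{-12}$ for all $i$ and
all $\Theta$ between $1$ and $\theta_i$. Let $K=8\max(K_0,K_2)$, and let $R$ be as in Lemma
\ref{comp}-(ii). Consider $f_t=f^\e_{t-\e}$ for $t\ge\e$. At time $\e$, it is bounded by
$\Psi_0=K_0P(\e)+K_2W$. So $f$ is a $K$-solution on some interval $(\e,T_*]$. We show that if $T_*$
is below some $T>0$ independent of $\e$, then on this interval
\begin{equation}\label{boot}
f\le4K_0P+2K_2W\le\frac K2(P+W).
\end{equation}

By \eqref{up}, $Q(f,\Psi_0)\le C\e^{-3/2}\Psi_0$. The maximum principle thus gives
$f\le\frac32\Psi_0$ for $t\le\e+s_0\e^{3/2}$, where $s_0>0$ does not depend on $\e$. For such times,
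$\Psi_0\le(1+o(1))K_0P(t)$ on $\{Y\le R\}$. For later times, Proposition \ref{therm} gives
$f\le K_0P+o(1)t^{-3/2}$ on $\{Y\le R\}$. In both cases, $f\le2K_0P$ on $\{Y\le R\}$ if $T$ is small.
Lemma \ref{comp}-(ii) now yields \eqref{boot}. By (GS), the supremum of $f_t/(P+W)$ is continuous
in $t$. Hence \eqref{boot} holds on the whole of $[\e,T]$, for every $\e<T$.

In particular, $f_{T/2}\le CW$ for $\e<T/2$, so its entropy is bounded uniformly in $\e$. Its mass,
momentum and energy tend to those of $f_0$, which has positive variance. After a translation and a
scaling, (X) bounds $f$ on $[T,T']\times\rr^3$ for any $T'$, uniformly in $\e$. Then $Q(f,W)\le CW$,
and the maximum principle gives $f\le C_{T'}W$ on $[T,T']$.

By these bounds and interior estimates, every sequence $\e\to0$ has a subsequence along which
$f^\e$ converges, locally uniformly on $(0,\infty)\times\rr^3$, to a solution $\tf$. It is smooth by
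the usual Schauder iteration, and it tends weakly to $f_0$ by Lemma \ref{coef}. It satisfies
\eqref{boot} on $(0,T]$. So it is admissible with $q=12$ on every bounded interval. It also
satisfies \eqref{ref}, because $K_2=0$ if $g_0=0$.

{\it Point (i).} Let $f$ be any admissible solution. We apply Theorem \ref{fonda} to $f$ and to the
solution $\tf$ just built. By Gronwall's lemma, $X=0$, that is $f=\tf$, on some interval $(0,T_1]$.

For $t\ge T_1$, $f$ and $A[f]$ are bounded. Comparing $f$ with
$e^{Ct}(C W+\delta\la v\ra^{-q'})$, where $3<q'<\min(q,12)$, and letting $\delta\to0$, we get
$f\le CW$. Thus $f$ has bounded energy, and (F) shows that $f=\tf$ as long as $f$ is defined.

{\it Point (ii).} Existence has been proved. By (i), the limit $\tf$ does not depend on the
subsequence, so the whole family $f^\e$ converges.

{\it Point (iii).} By Proposition \ref{therm}, $|f_t-M|\le o(1)t^{-3/2}$ on $\{Y\le L\}$ for every
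$L$. Elsewhere, $|f_t-M|\le CL^{-12}t^{-3/2}+C$. This gives the first limit. For the second one,
the integral of $|f_t-M-g_0|$ over $\{d\le\delta\}$ is at most $o(1)+CL^{-9}+C\delta^3$. The
integral over $\{d>\delta\}$ tends to $0$ by Lemma \ref{ener} and \eqref{env}. We let $t\to0$, and
then $L\to\infty$ and $\delta\to0$.
\end{proof}

\end{document}
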